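# On the Uniform Hyperbolicity and Generation Problems for Semigroups of 2×2 Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that no algorithm can separate the two extreme kinds of finitely generated semigroups of $2\times2$ rational matrices with determinant one. From an input of a fixed machine we compute a finite subset of $\mathrm{SL}(2,\mathbb Z[\frac12])$ in which only one matrix depends on the input. If the machine rejects, the set is *uniformly hyperbolic*: the norms of all products grow exponentially with their length. If the machine accepts, the set generates the whole of $\mathrm{SL}(2,\mathbb Z[\frac12])$ as a semigroup. Every property that separates these two cases is therefore undecidable. This includes uniform hyperbolicity, discreteness, density, generation, and the presence of the identity matrix in the semigroup or in its closure. The proof simulates a counter machine in the relative position of two Cantor sets on the real line. It also yields two fixed Cantor sets whose difference set has undecidable membership, and it shows that membership in the spectrum of a one-dimensional random Schrödinger operator is undecidable. Finally, we prove that $\mathbb Z$ is the only ring of real algebraic numbers over which uniform hyperbolicity is decidable.

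## 1 Introduction

A finite set $\mathcal A$ of square matrices describes a linear system that may switch freely between several modes. Questions about the system become questions about the semigroup $\langle\mathcal A\rangle$ of nonempty products. The best known are the *membership problem*, which asks whether a given matrix lies in $\langle\mathcal A\rangle$, and its special cases for the identity matrix (the *identity problem*) and the zero matrix (*mortality*).

The identity problem is undecidable in $\mathrm{SL}(4,\mathbb Z)$ [3], already for eight generators [11]. It is decidable in $\mathrm{SL}(2,\mathbb Z)$ [2, 6], in the Heisenberg groups [11], and in all virtually solvable matrix groups over the algebraic numbers [4]. The classical undecidability proofs embed pairs of words into matrices. There is no such embedding into $2\times2$ matrices [5] or, as Ko, Niskanen and Potapov showed, into $\mathrm{SL}(3,\mathbb Z)$ [11]. This suggested that low-dimensional semigroups might be algorithmically tame. However, Quartz, Shevchenko, De Sterck and Liu [15] recently proved that mortality is undecidable for $2\times2$ integer matrices.

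Mortality asks for an exact equality, which an arbitrarily small perturbation destroys. One could still hope to determine the overall shape of a semigroup of $2\times2$ matrices, for instance whether it is discrete or dense. For *groups* of real algebraic $2\times2$ matrices, discreteness is indeed decidable [7, 10]. For semigroups the basic question of this kind is the following.

**Problem 1 (Uniform hyperbolicity).** Let $\mathcal A\subseteq\mathrm{SL}(2,\mathbb R)$ be a finite set of matrices with algebraic entries. Do there exist $c>0$ and $\kappa>1$ such that $\|A_1\cdots A_k\|\ge c\kappa^k$ for all $k$ and all $A_1,\dots,A_k\in\mathcal A$?

A set with this property is *uniformly hyperbolic*. Equivalently, its lower spectral radius is greater than one. Such a set generates a discrete semigroup without the identity matrix, and membership in that semigroup is decided by a bounded search. These sets were studied by Yoccoz [17] and by Avila, Bochi and Yoccoz [1], who characterised them by invariant families of cones and described the case of two matrices completely. Jacques and Short [8] studied the related discreteness properties of semigroups. Invariant cones give a procedure that halts on the positive instances of Problem 1. We show that no procedure halts exactly on the negative ones.

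Our main result, Theorem 13, is stronger. Let $\Gamma$ be a finitely generated subgroup of $\mathrm{SL}(2,\mathbb R)$ that contains $\mathrm{SL}(2,\mathbb Z)$ and a diagonal matrix of infinite order, such as $\mathrm{SL}(2,\mathbb Z[\frac12])$ or $\mathrm{SL}(2,\mathbb Z[\sqrt2])$. Then *the uniformly hyperbolic subsets of $\Gamma$ are recursively inseparable from the finite sets that generate all of $\Gamma$ as a semigroup*. As with the Adian–Rabin theorem for group presentations [16], one construction makes a whole class of properties undecidable. The two cases are also robustly different. Uniform hyperbolicity survives small perturbations, and so does the presence of an elliptic product, which excludes it.

We give three further results.

- There are two fixed Cantor sets $K_1,K_2\subseteq\mathbb R$, defined by rational Möbius maps, for which it is undecidable whether $K_1$ meets $K_2+s$ for a given rational $s$ (Theorem 11). Intersections of this kind are central to the theory of homoclinic tangencies [14].
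- It is undecidable whether $0$ lies in the spectrum of a one-dimensional Schrödinger operator whose potential is a random concatenation of given rational blocks (Corollary 16).
- Over a ring $R$ of real algebraic numbers, Problem 1 is decidable if and only if $R=\mathbb Z$ (Theorem 18).

The closest earlier work is [15]. From it we take the ideas of storing a counter as a run of zero digits, of matrices that delete one expected digit, of changing counters by maps $x\mapsto x/(1+hx)$, and of recording control states by translations. That construction follows a single point $p$-adically and runs a machine backwards, with guesses. It does not control the real dynamics of the products. Our configuration is instead a matrix, multiplied on both sides. It is the relative position of two Cantor sets, in the spirit of the renormalisation of Moreira and Yoccoz [13]. The second side lets us run a machine forwards, deterministically and for unlimited time, which is what we need in order to control *all* products.

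## 2 Preliminaries

The identity matrix is denoted by $\mathbf I$. A matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ acts on $\mathbb P^1=\mathbb R\cup\{\infty\}$ by $x\mapsto(ax+b)/(cx+d)$. An element of $\mathrm{SL}(2,\mathbb R)$ is *hyperbolic* if its trace has absolute value greater than $2$, and *elliptic* if that value is less than $2$.

We use two known characterisations of uniform hyperbolicity. For (ii) see [1, Theorem 2.2], and for (iii) see, e.g., [18].

**Lemma 2.** *For a finite set $\mathcal A\subseteq\mathrm{SL}(2,\mathbb R)$ the following are equivalent.*

*(i) $\mathcal A$ is uniformly hyperbolic.*

*(ii) There is a nonempty open set $M\subseteq\mathbb P^1$ with $\overline M\ne\mathbb P^1$ and $A(\overline M)\subseteq M$ for all $A\in\mathcal A$.*

*(iii) There is no bounded sequence $(v_n)_{n\in\mathbb Z}$ of nonzero vectors with $v_n\in\mathcal Av_{n-1}$ for all $n$.*

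*The set $M$ in (ii) can be chosen to be a finite union of intervals.*

The inclusions in (ii) are strict, so the intervals can be given rational endpoints. Hence the positive instances of Problem 1 are recursively enumerable.

A *Möbius Cantor set* is the attractor of finitely many, and at least two, Möbius maps that contract a compact interval of $\mathbb R$ into itself with pairwise disjoint images. It is *rational* if the maps have rational coefficients.

A *two-counter machine* has finitely many states, including an initial state $q_0$ and two halting states $q_{\rm acc}$ and $q_{\rm rej}$. Every non-halting state $q$ carries a vector $(i,j)\in\{(0,0),(\pm1,0),(0,\pm1)\}$. The configuration $(q,m,n)$, where $m,n\ge0$, is followed by $(q',m+i,n+j)$. Here $q'$ is determined by $q$ and by which of $m,n$ are zero.

The usual conditional decrement is a test followed by a decrement. We may therefore assume that a run starting in $q_0$ never decrements a zero counter. We may also assume that both counters are emptied before $q_{\rm acc}$ is entered. The run *on input $m$* starts from $(q_0,m,0)$.

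Two-counter machines simulate Turing machines when the input $k$ is given as $2^k$ [12]. Applying this to a recursively inseparable pair of recursively enumerable sets gives the next lemma. We fix its machine for the rest of the paper.

**Lemma 3.** *There is a two-counter machine $\mathcal M$ such that no decidable set contains all inputs accepted by $\mathcal M$ and no input rejected by $\mathcal M$. In particular, the halting problem of $\mathcal M$ is undecidable.*

Finally, put
$$U(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad L(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad C_\pm=L(\pm1)U(\mp1).$$

**Lemma 4.** *For every $x$ we have $JL(x)J^{-1}=U(-x)$ and $C_\pm L(x)U(\pm1)=U(-x)L(\pm1)$.*

*Proof.* The first identity is immediate. Both sides of the second are equal to $\left(\begin{smallmatrix}1\mp x&-x\\\pm1&1\end{smallmatrix}\right)$. ∎

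## 3 On simulating a counter machine by multiplication on both sides

In this section $t$ is an indeterminate. For $g\in\mathrm{SL}(2,\mathbb Z[t])$, let $\bar g\in\mathrm{SL}(2,\mathbb Z)$ be its *reduction*, obtained by setting $t=0$. Define an automorphism of $\mathrm{SL}(2,\mathbb Z[t,t^{-1}])$ by
$$\begin{pmatrix}a&b\\c&d\end{pmatrix}^{\uparrow}=\begin{pmatrix}a&b/t\\tc&d\end{pmatrix},$$
and write $g^{\uparrow w}$ for the result of applying it $w$ times. We have $U(t^k)^\uparrow=U(t^{k-1})$ and $L(t^k)^\uparrow=L(t^{k+1})$. So $U(t^k)$ counts down, and becomes visible in the reduction after exactly $k$ steps, while $L(t^k)$ counts up. Lemma 4 turns a count of the second kind into one of the first.

A *letter* is a matrix $\lambda\in\mathrm{SL}(2,\mathbb Z[t])$ whose *digit* $\delta(\lambda)=\bar\lambda^{-1}(0)$ lies in $\frac12\mathbb Z$. A pair of letters $(\lambda,\rho)$ defines the *step*
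$$g\longmapsto(\lambda g\rho^{-1})^\uparrow .$$
The step is *legal* at $g\in\mathrm{SL}(2,\mathbb Z[t])$ if the result again has entries in $\mathbb Z[t]$.

**Lemma 5.** *The step $(\lambda,\rho)$ is legal at $g$ if and only if $\bar g(\delta(\rho))=\delta(\lambda)$.*

*Proof.* The step is legal exactly when $t$ divides the upper-right entry of $\lambda g\rho^{-1}$. This means that $\bar\lambda\bar g\bar\rho^{-1}$ fixes $0$. ∎

The *right alphabet* $\mathcal R$ consists of the following six letters.

| name | letter | digit |
|---|---|---|
| wait | $\mathbf I$ | $0$ |
| $\mathrm{start}_e$, for $e=0,1,2$ | $L(-t^e)U(2e+2)$ | $-2e-2$ |
| turn | $U(2)J$ | $1/2$ |
| stop | $U(2)L(-1)$ | $2$ |

Their digits are distinct, and *no two of them differ by $1$*.

We encode the counter values $(m,n)$ by $U(t^a+t^{a+d})$, where $a=m+1$ and $d=n+1$. Suppose that the machine adds $(i,j)$ to its counters. Put
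$$a'=a+i,\qquad d'=d+j,\qquad e=1+i+j,\qquad \sigma=a+d+e=a'+d'+1 .$$
Then $a,d,a',d'\ge1$ and $e\in\{0,1,2\}$. The update is carried out by the seven steps $(\lambda_\varphi,\rho_\varphi)$ of Table 1, separated by *waits*, that is, steps $(\mathbf I,\mathbf I)$. The letters depend on $(i,j)$ but not on the counters.

| $\varphi$ | $h_\varphi$ | $\lambda_\varphi$ | $\rho_\varphi$ | $\lambda_\varphi h_\varphi\rho_\varphi^{-1}$ | $w_\varphi$ |
|---|---|---|---|---|---|
| 0 | $U(t^a+t^{a+d})$ | $U(2e+2)$ | $\mathrm{start}_e$ | $U(t^a+t^{a+d})L(t^e)$ | $a$ |
| 1 | $U(1+t^d)L(t^{a+e})$ | $C_+$ | $\mathbf I$ | $L(1)U(t^d)L(t^{a+e})$ | $d$ |
| 2 | $L(t^d)U(1)L(t^\sigma)$ | $C_+$ | $\mathbf I$ | $U(-t^d)L(1+t^\sigma)$ | $d$ |
| 3 | $U(-1)L(t^d+t^{d+\sigma})$ | $L(-t^{1+j})U(2)JU(1)$ | turn | $L(-t^{1+j})U(-t^d-t^{d+\sigma})$ | $d$ |
| 4 | $L(-t^{d'+1})U(-1-t^\sigma)$ | $C_-$ | $\mathbf I$ | $U(t^{d'+1})L(-1)U(-t^\sigma)$ | $d'+1$ |
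| 5 | $U(1)L(-t^{d'+1})U(-t^{a'})$ | $L(-t)U(-1)$ | $\mathbf I$ | $L(-t-t^{d'+1})U(-t^{a'})$ | $a'$ |
| 6 | $L(-t^{a'+1}-t^\sigma)U(-1)$ | $U(2)C_-$ | stop | $U(t^{a'+1}+t^\sigma)$ | $1$ |

**Table 1.** One update of the counters.

Let $h_7=U(t^{a'}+t^{a'+d'})$ be the code of the new counter values, and let
$$(c_0,\dots,c_6)=(0,1,1,-1,-1,1,-1).$$

**Lemma 6.** *The fifth column of Table 1 is correct. Moreover, for $0\le\varphi\le6$:*

*(i) $(\lambda_\varphi h_\varphi\rho_\varphi^{-1})^{\uparrow w_\varphi}=h_{\varphi+1}$;*

*(ii) for $1\le w<w_\varphi$, the matrix $(\lambda_\varphi h_\varphi\rho_\varphi^{-1})^{\uparrow w}$ has entries in $\mathbb Z[t]$ and reduction $\mathbf I$;*

*(iii) $\bar h_\varphi=U(c_\varphi)$ and $\delta(\lambda_\varphi)=\delta(\rho_\varphi)+c_\varphi$.*

*Proof.* Rows 0, 1 and 5 use only the additivity of $U$ and $L$. Row 3 uses the first identity of Lemma 4, and rows 2, 4 and 6 use the second. For instance, with $x=t^{a'+1}+t^\sigma$, row 6 reads
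$$U(2)\,C_-L(-x)U(-1)\,L(1)U(-2)=U(2)\,U(x)L(-1)\,L(1)U(-2)=U(x).$$

For (i), lower the exponents inside each $U$ by $w_\varphi$ and raise those inside each $L$ by $w_\varphi$. Then use $a+d+e=\sigma$, $d+1+j=d'+1$ and $\sigma-d'-1=a'$.

In each row, $w_\varphi$ is at most the least exponent inside a $U$ in the fifth column. So for $1\le w<w_\varphi$ all exponents are positive, which proves (ii).

The reductions in (iii) are read off from the second column. The digits of $\lambda_0,\dots,\lambda_6$ are $-2e-2,\ 1,\ 1,\ -\frac12,\ -1,\ 1,\ 1$, as required. ∎

**Example 7.** Let $(m,n)=(1,0)$ and $(i,j)=(-1,0)$. The update takes nine steps, of which the second and the seventh are waits:
$$\begin{aligned}U(t^2+t^3)&\to U(t+t^2)L(t)\to U(1+t)L(t^2)\to L(t)U(1)L(t^3)\to U(-1)L(t+t^4)\\&\to L(-t^2)U(-1-t^3)\to U(t)L(-t)U(-t^2)\to U(1)L(-t^2)U(-t)\\&\to L(-t^2-t^3)U(-1)\to U(t+t^2).\end{aligned}$$

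Next we add the finite control. There are exactly $m$ waits between rows 0 and 1, and exactly $n$ waits between rows 1 and 2. This provides the zero tests.

A *mode* is a tuple $(q,\varphi,z_1,z_2)$, where $q$ is a state of $\mathcal M$, the number $\varphi\in\{0,\dots,6\}$ is the next row, and $z_1,z_2\in\{0,1\}$. If $q$ is a halting state, the mode has no transitions. Otherwise it has the following ones.

- There is a transition labelled by the letter $\lambda_\varphi$ that corresponds to the vector $(i,j)$ of $q$. For $\varphi<6$ it leads to $(q,\varphi+1,z_1,z_2)$. For $\varphi=6$ it leads to $(q',0,0,0)$. Here $q'$ is the successor of $q$ in the case where counter $k$ is zero exactly when $z_k=0$.
- If $\varphi\ge1$, there is also a transition labelled $\mathbf I$. It sets $z_\varphi=1$ if $\varphi\in\{1,2\}$, and changes nothing else.

Number the modes $0,\dots,N-1$, so that $(q_0,0,0,0)$ has number $0$. Let $\nu_{\rm acc}$ be the number of $(q_{\rm acc},0,0,0)$. For every transition $\nu\to\nu'$ with label $\lambda$, the *left alphabet* $\mathcal L$ contains the letter
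$$U(20\nu't)\,\lambda\,U(-20\nu),\qquad\text{whose digit is }20\nu+\delta(\lambda). \tag{1}$$
The digits of the labels lie in $[-6,1]$, and $\delta(\lambda_\varphi)\neq0$. Hence the letters of $\mathcal L$ have distinct digits. Put
$$g_{\rm acc}=U(20\nu_{\rm acc}+t+t^2).$$

**Lemma 8.** *Let $g_0=U(t^{m+1}+t^{m+2})$, and let $g_0,g_1,\dots$ be a maximal sequence obtained by legal steps from $\mathcal L\times\mathcal R$.*

*(i) At each $g_k$ at most one step is legal.*

*(ii) Each $g_k$ has the form $U(20\nu)h$, where $\nu$ is a mode and $\bar h=U(c)$ with $c\in\{0,\pm1\}$. The matrix $h$ is a product of at most three matrices $U(x)$ or $L(x)$, in which $x$ is a sum of at most two terms $\pm t^l$ with $l\ge0$.*

*(iii) The sequence is infinite if and only if $\mathcal M$ does not halt on $m$. The mode $\nu_{\rm acc}$ occurs if and only if $\mathcal M$ accepts $m$, and then the sequence ends with $g_{\rm acc}$.*

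*Proof.* The letter (1), paired with $\rho$, sends $U(20\nu)h$ to $U(20\nu')(\lambda h\rho^{-1})^\uparrow$. We show by induction that $h$ runs through the matrices of Lemma 6, and that $\nu$ records the current state and the next row. This is true for $g_0$, which encodes $(q_0,m,0)$.

Suppose that a step is legal at $U(20\nu)h$, where $\bar h=U(c)$. Let $\rho$ be its right letter, and let its left letter come from a transition out of a mode $\mu$ with label $\lambda$. By Lemma 5,
$$20\mu+\delta(\lambda)=20\nu+c+\delta(\rho).$$
Both $\delta(\lambda)$ and $c+\delta(\rho)$ lie in $[-7,3]$. Therefore $\mu=\nu$ and $\delta(\lambda)=c+\delta(\rho)$. In particular, no step is legal in a halting state. Otherwise let $\varphi$ be the next row. There are three cases.

1. *$\varphi=0$.* Then $c=0$ and the only label is $\lambda_0$. This forces $\rho=\rho_0$.
2. *$\varphi\ge1$ and $h_\varphi$ has not been reached yet.* Then $c=0$. The label $\lambda_\varphi$ would require $\delta(\rho)=\delta(\rho_\varphi)\pm1$, which is impossible in $\mathcal R$. So $\lambda=\rho=\mathbf I$.
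3. *$\varphi\ge1$ and $h=h_\varphi$.* Then $c=c_\varphi=\pm1$. The label $\mathbf I$ would require $\delta(\rho)=\mp1$, which is not a digit of $\mathcal R$. So $\lambda=\lambda_\varphi$ and $\rho=\rho_\varphi$.

In each case the remaining step is legal and is the one prescribed by Lemma 6. When row 6 is reached, $z_1=0$ holds exactly if the first counter was zero before the update, and likewise for $z_2$. So the next state is chosen correctly. The sequence thus follows the run of $\mathcal M$, and all three claims follow. ∎

## 4 The intersection problem for Cantor sets

From now on, $\Gamma\le\mathrm{SL}(2,\mathbb R)$ is a finitely generated group containing $\mathrm{SL}(2,\mathbb Z)$ and a diagonal matrix of infinite order. Taking powers, we find
$$T=\begin{pmatrix}\tau^{-1}&0\\0&\tau\end{pmatrix}\in\Gamma$$
with $\tau>0$ as small as we wish. We substitute $t=\tau^2$ in all matrices of Section 3. Reductions, digits and legality keep the meaning they had before the substitution.

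Now $g^\uparrow=TgT^{-1}$. The matrices $U(t^l)$ and $L(t^l)$ are conjugates of $U(1)$ and $L(1)$ by powers of $T$, so all letters lie in $\Gamma$. It also follows that the closure of $\Gamma$ contains every $U(x)$ and $L(x)$. Hence $\Gamma$ is dense in $\mathrm{SL}(2,\mathbb R)$.

For a letter $\lambda$ put $f_\lambda=(T\lambda)^{-1}$, so that $f_\lambda(x)=\lambda^{-1}(tx)$. If the steps of Lemma 8 are $(\lambda^{(1)},\rho^{(1)}),(\lambda^{(2)},\rho^{(2)}),\dots$, then
$$g_k=\bigl(f_{\lambda^{(1)}}\cdots f_{\lambda^{(k)}}\bigr)^{-1}\,g_0\,f_{\rho^{(1)}}\cdots f_{\rho^{(k)}}. \tag{2}$$

For $r\in\frac12\mathbb Z$, the *cell* of $r$ is $D_r=[r-\frac18,r+\frac18]$. Distinct cells are at distance at least $\frac14$. Besides the digits we use three extra points,
$$p=-20,\qquad p'=20N+20,\qquad p''=p'+20\nu_{\rm acc}.$$
The interval $\Omega=[-40N-30,\,40N+30]$ contains the cells of all digits and extra points, together with their $1$-neighbourhoods.

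**Lemma 9.** *The following hold for all sufficiently small $t>0$.*

*(i) For every $\lambda\in\mathcal L\cup\mathcal R$ we have $f_\lambda(\Omega)\subseteq D_{\delta(\lambda)}$ and $|f_\lambda'|\le\frac12$ on $\Omega$.*

*(ii) For every input $m$ and every $g_k$ as in Lemma 8, we have $|g_k(x)-\bar g_k(x)|<\frac14$ on $\Omega$.*

*Proof.* As $t\to0$, the map $\lambda^{-1}(tx)$ converges uniformly on $\Omega$ to the constant $\delta(\lambda)$, and its derivative is $O(t)$. There are finitely many letters, so (i) follows.

By Lemma 8(ii), the absolute values of the coefficients of each entry of $g_k$ sum to at most a constant $b$ that does not depend on $m$ or $k$. For $t<1$ each entry of $g_k$ is thus within $bt$ of the corresponding entry of $\bar g_k$. As $\bar g_k$ is one of finitely many translations, (ii) follows. ∎

Fix such a $t$. Let $K_1$ and $K_2$ be the attractors of $\{f_\lambda:\lambda\in\mathcal L\}$ and $\{f_\rho:\rho\in\mathcal R\}$. The digits within each alphabet are distinct, so both are Möbius Cantor sets.

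We also need two larger sets. By the contraction principle for the Hausdorff metric, there are unique nonempty compact sets $X,Y\subseteq\Omega$ with
$$X=D_p\cup D_{p''}\cup\bigcup_{\lambda\in\mathcal L}f_\lambda(X),\qquad Y=D_{p'}\cup\bigcup_{\rho\in\mathcal R}f_\rho(Y).$$
Put $s_m=t^{m+1}+t^{m+2}$, so that $g_0$ is the translation by $s_m$.

**Lemma 10.**

*(i) If $\mathcal M$ rejects $m$, then $X\cap(Y+s_m)=\emptyset$.*

*(ii) $K_1\cap(K_2+s_m)\neq\emptyset$ if and only if $\mathcal M$ does not halt on $m$.*

*Proof.* Suppose that $y\in Y$ and $g_k(y)\in X$, and write $\bar g_k=U(20\nu+c)$. We have $y\in D_r$, where $r$ is $p'$ or a digit of $\mathcal R$. Similarly $g_k(y)\in D_l$, where $l$ is $p$, $p''$ or a digit of $\mathcal L$. By Lemma 9(ii),
$$|l-(r+20\nu+c)|<\tfrac18+\tfrac14+\tfrac18=\tfrac12 .$$
Both numbers lie in $\frac12\mathbb Z$, so $l=r+20\nu+c$.

If $r=p'$, then $l\ge p'-1$ exceeds $p$ and every digit of $\mathcal L$. Hence $l=p''$, which forces $\nu=\nu_{\rm acc}$.

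If $r=\delta(\rho)$ with $\rho\in\mathcal R$, then $p<l<p''$. Hence $l=\delta(\lambda)$ for some $\lambda\in\mathcal L$. By Lemma 5 the step $(\lambda,\rho)$ is legal, so $g_{k+1}=f_\lambda^{-1}g_kf_\rho$ is defined. Moreover $Y\cap D_r=f_\rho(Y)$ and $X\cap D_l=f_\lambda(X)$. Therefore $y'=f_\rho^{-1}(y)$ lies in $Y$, and $g_{k+1}(y')\in X$.

By induction, if $g_0(Y)$ meets $X$, then the sequence $(g_k)$ is infinite or reaches the mode $\nu_{\rm acc}$. With Lemma 8(iii) this proves (i).

The same argument applies to $K_1$ and $K_2$, and now the extra points cannot occur. So if $g_0(K_2)$ meets $K_1$, the sequence is infinite. Conversely, assume that it is infinite. By (2),
$$g_0\bigl(f_{\rho^{(1)}}\cdots f_{\rho^{(k)}}(0)\bigr)=f_{\lambda^{(1)}}\cdots f_{\lambda^{(k)}}\bigl(g_k(0)\bigr),$$
and $g_k(0)\in\Omega$ by Lemma 9(ii). As $k\to\infty$, the left side converges to a point of $g_0(K_2)$ and the right side to a point of $K_1$. ∎

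**Theorem 11.** *There are rational Möbius Cantor sets $K_1$ and $K_2$ such that it is undecidable, given a dyadic rational $s$, whether $s\in K_1-K_2$. Their Hausdorff dimensions can be made arbitrarily small.*

*Proof.* Take $\Gamma=\mathrm{SL}(2,\mathbb Z[\frac12])$ and apply Lemmas 3 and 10(ii). The number of maps does not depend on $t$ and their derivatives are $O(t)$, so the dimensions tend to $0$ with $t$. ∎

## 5 Undecidability of uniform hyperbolicity and of generation

In a semigroup the generators can be multiplied in any order, whereas (2) keeps the two alphabets on opposite sides of $g_0$. To deal with this, we conjugate the right alphabet so that its Cantor set lies inside the cell $D_p$. The conjugating matrix is
$$W=U(p)\,T^{-1}J\,U(-p')\in\Gamma,\qquad W(x)=p-\frac t{x-p'},\qquad W^{-1}(x)=p'-\frac t{x-p}.$$

We also need generators of $\Gamma$ in a suitable position. For any $\gamma\in\Gamma$, the conditions $\theta(p)\notin\Omega$ and $\gamma\theta^{-1}(p)\notin\Omega$ define an open set of matrices $\theta\in\mathrm{SL}(2,\mathbb R)$. This set is nonempty because the action on $\mathbb P^1$ is $2$-transitive. By density it contains some $\theta\in\Gamma$, and we can write $\gamma=(\gamma\theta^{-1})\theta$. Doing this for a finite symmetric generating set, we obtain $\gamma_1,\dots,\gamma_\ell$ that generate $\Gamma$ as a semigroup and satisfy $\gamma_i(p)\notin\Omega$. They do not depend on $t$.

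Now define
$$\begin{aligned}A_\lambda&=f_\lambda^{-1}&&(\lambda\in\mathcal L),&\qquad B_\rho&=Wf_\rho W^{-1}&&(\rho\in\mathcal R),\\ E_i&=\gamma_iWg_{\rm acc}^{-1}&&(1\le i\le\ell),&\qquad G_m&=U(s_m)W^{-1}.\end{aligned}$$
Let $\mathcal A\subseteq\Gamma$ consist of all $A_\lambda$, $B_\rho$ and $E_i$. This set does not depend on $m$.

We take $t$ small enough for Lemma 9 and for the inclusions
$$W(\mathbb P^1\setminus D_{p'})\subseteq D_p,\qquad W^{-1}(\mathbb P^1\setminus D_p)\subseteq D_{p'},\qquad E_i(\mathbb P^1\setminus D_{p''})\subseteq\mathbb P^1\setminus\Omega. \tag{3}$$
The first two hold for $t\le\frac1{64}$. For the third, note that $Wg_{\rm acc}^{-1}(x)=p-t/(x-p''-t-t^2)$. This tends to $p$ uniformly outside $D_{p''}$, and $\gamma_i(p)\notin\Omega$.

**Lemma 12.** *If $X\cap(Y+s_m)=\emptyset$, then $\mathcal A\cup\{G_m\}$ is uniformly hyperbolic.*

*Proof.* Write $Z^\eta$ for the closed $\eta$-neighbourhood of a compact set $Z\subseteq\mathbb R$. Choose $0<\eta<\frac18$ such that $X^\eta$ and $Y^\eta+s_m$ are disjoint. Both $X^\eta$ and $Y^\eta$ lie in $\Omega$. Put $Y_0=\bigcup_{\rho\in\mathcal R}f_\rho(Y)$ and
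$$M_1=\mathbb P^1\setminus X^\eta,\qquad M_2=W(\operatorname{int}Y_0^\eta),\qquad M=M_1\cup M_2 .$$
We verify condition (ii) of Lemma 2 for the nonempty open set $M$.

The set $\overline{M_1}$ misses $X^{\eta/2}$, and in particular it misses $D_p$ and $D_{p''}$. The set $Y_0^\eta$ misses $D_{p'}$, so $\overline{M_2}\subseteq W(Y_0^\eta)\subseteq D_p$ by (3). It follows that
$$\overline M\cap D_{p''}=\emptyset\qquad\text{and}\qquad W^{-1}(\overline M)\subseteq D_{p'}\cup Y_0^\eta\subseteq Y^\eta. \tag{4}$$
In particular $\overline M\neq\mathbb P^1$. It remains to consider the four kinds of generators.

1. By (3) and (4), $E_i(\overline M)\subseteq\mathbb P^1\setminus\Omega\subseteq M_1$.
2. By (4) and the choice of $\eta$, we have $G_m(\overline M)\subseteq Y^\eta+s_m\subseteq M_1$.
3. By (4) and Lemma 9(i), $B_\rho(\overline M)\subseteq Wf_\rho(Y^\eta)\subseteq W(Y_0^{\eta/2})\subseteq M_2$.
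4. If $A_\lambda(x)\notin M_1$, then $x\in f_\lambda(X^\eta)\subseteq(f_\lambda(X))^{\eta/2}$. This set lies in $X^{\eta/2}$, so it misses $\overline{M_1}$. It also misses $D_p$, and hence $\overline{M_2}$, because $f_\lambda(X)$ lies in a different cell. Therefore $A_\lambda(\overline M)\subseteq M_1$. ∎

**Theorem 13.** *Let $\Gamma\le\mathrm{SL}(2,\mathbb R)$ be a finitely generated group containing $\mathrm{SL}(2,\mathbb Z)$ and a diagonal matrix of infinite order. There are a finite set $\mathcal A\subseteq\Gamma$ and elements $G_m\in\Gamma$, computable from $m$ as words in the generators of $\Gamma$, with the following properties.*

*(i) If $\mathcal M$ rejects $m$, then $\mathcal A\cup\{G_m\}$ is uniformly hyperbolic.*

*(ii) If $\mathcal M$ accepts $m$, then $\langle\mathcal A\cup\{G_m\}\rangle=\Gamma$.*

*Consequently, the uniformly hyperbolic finite subsets of $\Gamma$ are recursively inseparable from the finite subsets that generate $\Gamma$ as a semigroup.*

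*Proof.* Since $U(t^l)=T^{-l}U(1)T^l$, a word for $G_m$ is computable from $m$. Part (i) follows from Lemmas 10(i) and 12.

For part (ii), equation (2) gives
$$A_{\lambda^{(k)}}\cdots A_{\lambda^{(1)}}\;G_m\;B_{\rho^{(1)}}\cdots B_{\rho^{(k)}}=g_kW^{-1}.$$
If $\mathcal M$ accepts $m$, then $g_k=g_{\rm acc}$ for some $k$. The semigroup then contains $E_i\,g_{\rm acc}W^{-1}=\gamma_i$ for every $i$, so it equals $\Gamma$.

The last statement follows from Lemma 3. ∎

**Corollary 14.** *Let $\Gamma$ be as in Theorem 13 and have algebraic entries, for example $\Gamma=\mathrm{SL}(2,\mathbb Z[\frac12])$. Any property of finite subsets of $\Gamma$ that holds for all uniformly hyperbolic sets, and fails for all sets generating $\Gamma$ as a semigroup, is undecidable. This is so even if all matrices but one are fixed. In particular, the following questions about a finite set $\mathcal B\subseteq\Gamma$ are undecidable.*

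1. *Is $\mathcal B$ uniformly hyperbolic?*
2. *Is $\langle\mathcal B\rangle$ discrete? Is it dense in $\mathrm{SL}(2,\mathbb R)$?*
3. *Is $\langle\mathcal B\rangle$ equal to $\Gamma$? Is it a group?*
4. *Does $\langle\mathcal B\rangle$ contain an elliptic matrix?*
5. *Does $\langle\mathcal B\rangle$ contain $\mathbf I$? Does its closure contain $\mathbf I$?*

*Proof.* The first claim restates Theorem 13. A uniformly hyperbolic set has only finitely many products below any given norm, and every product has spectral radius greater than one. Its semigroup is thus closed, discrete and consists of hyperbolic matrices. On the other hand, $\Gamma$ is a dense group containing the elliptic matrix $J$. So every listed question has opposite answers in the two cases. ∎

**Corollary 15.** *For uniformly hyperbolic subsets of $\mathrm{SL}(2,\mathbb Q)$, the least number of intervals in a set $M$ as in Lemma 2(ii) is not bounded by any computable function of the input.*

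*Proof.* For a given number of intervals, the existence of $M$ is a first-order sentence over the ordered field of real numbers, and is therefore decidable. A computable bound would decide Problem 1. ∎

Next we turn to Schrödinger operators. A *block* is a nonempty finite sequence of rational numbers. Given finitely many blocks, form a potential $V\colon\mathbb Z\to\mathbb Q$ by concatenating blocks chosen independently and uniformly. Consider the operator
$$(H\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)\qquad\text{on }\ell^2(\mathbb Z).$$
Its spectrum is almost surely equal to a fixed compact set $\Sigma$.

The *transfer matrix* of a block $(v_1,\dots,v_k)$ at energy $0$ is $U(-v_k)J\cdots U(-v_1)J$. By Johnson's theorem [9] (see [18] for the discrete case), $0\notin\Sigma$ if and only if the transfer matrices of the blocks form a uniformly hyperbolic set.

**Corollary 16.** *It is undecidable whether $0\in\Sigma$, even if the blocks are fixed apart from one entry of one block.*

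*Proof.* The matrices $U(-v)J$ with $v\in\mathbb Q$ generate $\mathrm{SL}(2,\mathbb Q)$ as a semigroup. Indeed, they include $J$, which has order four, and so they produce every $U(x)$ and $L(x)$.

Take $\Gamma=\mathrm{SL}(2,\mathbb Z[\frac12])$, and choose blocks whose transfer matrices are $W^{-1}$ and the elements of $\mathcal A$. Subtracting $s_m$ from the last entry of the block of $W^{-1}$ changes its transfer matrix to $G_m$. Now apply Theorem 13. ∎

## 6 Decidability over the integers

The diagonal matrix in Theorem 13 cannot be dispensed with. In $\mathrm{SL}(2,\mathbb Z)$, a failure of uniform hyperbolicity always has a finite witness.

**Lemma 17.** *A finite set $\mathcal B\subseteq\mathrm{SL}(2,\mathbb Z)$ is not uniformly hyperbolic if and only if $\langle\mathcal B\rangle$ contains a matrix of trace $2$, or contains matrices $P,C,Q$ with $PCQ=C$.*

*Proof.* The powers of a matrix of trace $2$ grow at most linearly, and $PCQ=C$ implies $P^kCQ^k=C$ for all $k$. So either condition excludes uniform hyperbolicity.

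Conversely, suppose that $\mathcal B$ is not uniformly hyperbolic and that no product has trace $2$. By Lemma 2(iii) there are a vector $v\ne0$ and matrices $P_n$, for $n\in\mathbb Z$, such that $P_0=\mathbf I$, $P_nP_{n-1}^{-1}\in\mathcal B$, and the vectors $P_nv$ are bounded.

These vectors are pairwise distinct, since a product that fixes a nonzero vector has trace $2$. Hence $v$ is not a multiple of an integer vector, so it defines an irrational point $\xi\in\mathbb P^1$. The integer matrices $P_n$ are also distinct, so $\|P_n\|\to\infty$ as $|n|\to\infty$. Since $P_nv$ is bounded, the most contracted direction of $P_n$ tends to $\xi$. Thus $P_n^{-1}(z)\to\xi$ as $|n|\to\infty$, for every $z$ in the upper half-plane.

Let $\Delta$ be a triangle of the Farey tessellation. The dual graph of this tessellation is a trivalent tree, on which $\mathrm{SL}(2,\mathbb Z)$ acts with finite stabilisers. Consecutive triangles $P_n^{-1}\Delta$ are at bounded distance in this tree.

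As $\xi$ is irrational, infinitely many Farey edges $e_1,e_2,\dots$ separate $\Delta$ from $\xi$. Both halves of the sequence $(P_n^{-1}\Delta)$ must cross each of them. So there are $n_k\to\infty$ and $n_k'\to-\infty$ such that $P_{n_k}^{-1}\Delta$ and $P_{n_k'}^{-1}\Delta$ are at bounded tree distance from $e_k$. The matrices $P_{n_k}P_{n'_k}^{-1}$ then take only finitely many values.

Choose $k$ and $l$ that give the same value $C$ and satisfy $n_l'<n_k'<n_k<n_l$. Then
$$C=(P_{n_l}P_{n_k}^{-1})\;C\;(P_{n_k'}P_{n_l'}^{-1}),$$
and all three factors lie in $\langle\mathcal B\rangle$. ∎

**Theorem 18.** *Let $R$ be a subring of the real algebraic numbers. Uniform hyperbolicity of finite subsets of $\mathrm{SL}(2,R)$ is decidable if and only if $R=\mathbb Z$.*

*Proof.* Over $\mathbb Z$, the positive instances are recursively enumerable by Lemma 2 and the negative instances by Lemma 17.

Otherwise take $\alpha\in R\setminus\mathbb Z$. Let $S$ consist of the infinite places of $\mathbb Q(\alpha)$ and the finite places at which $\alpha$ is not integral. As $\alpha$ is real and not in $\mathbb Z$, we have $|S|\ge2$. The ring $\mathbb Z[\alpha]$ has finite index in the ring of $S$-integers. By Dirichlet's unit theorem it therefore contains a unit $u\neq\pm1$. Apply Corollary 14 to the group generated by $\mathrm{SL}(2,\mathbb Z)$ and $\operatorname{diag}(u,u^{-1})$. ∎

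## 7 Concluding remarks

We have shown that in dimension two even the coarsest distinction between matrix semigroups, that between uniformly hyperbolic and everything, is undecidable once one leaves the integers. No embedding of pairs of words is involved.

The results do not settle the identity problem in $\mathrm{SL}(3,\mathbb Z)$ studied in [11]. They also say nothing about membership in finitely generated *subgroups* of $\mathrm{SL}(2,\mathbb Q)$, because the invariant set of Lemma 12 is not preserved by the inverses of the generators. Two further questions seem natural. Uniformly hyperbolic pairs are completely described in [1], and we do not know the least number of matrices for which Problem 1 is undecidable. We also do not know whether Theorem 11 holds for Cantor sets defined by affine maps.
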